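# Asymptotic completeness for relativistic atoms and molecules

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove existence and completeness of the Dollard wave operators for relativistic electrons with Coulomb interactions in the field of fixed nuclei. For the Chandrasekhar operator this holds for any number $N$ of electrons and at all energies. For the Brown–Ravenhall operator with the physical coupling it holds for every $N$ at excitation energies below $2mc^2$, for $N\le124$ below $112\,mc^2$, and for $N\le 10$ at all energies. Nothing is assumed about thresholds, embedded eigenvalues or the decay of eigenfunctions.

## 1. Introduction and results

### The models

We use units with $\hbar=c=m=1$. Put
$$\omega(p)=\sqrt{1+p^2},\qquad v(p)=p/\omega(p),\qquad V(x)=-\sum_k\frac{\gamma_k}{|x-R_k|},\qquad \gamma=\sum_k\gamma_k,$$
with finitely many distinct points $R_k\in\mathbb R^3$. Write $x_{ij}=x_i-x_j$ and $w_{ij}=|x_{ij}|^{-1}$. For $e^2>0$ we consider, on $\mathcal H_N=\bigwedge^NL^2(\mathbb R^3;\mathbb C^2)$, the form sum
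$$H_N=\sum_i(\omega_i+V_i)+e^2\sum_{i<j}W_{ij},\qquad V_i=T_i^*V(x_i)T_i,\quad W_{ij}=T_i^*T_j^*w_{ij}T_iT_j .$$
Here $\omega_i=\omega(p_i)$ and $T_i=T(p_i)$. There are two choices of $T$.

* **Chandrasekhar:** $T=1$ and $0\le\gamma_k<2/\pi$.
* **Brown–Ravenhall:** $T(p)=(2\omega(\omega+1))^{-1/2}\binom{\omega+1}{\boldsymbol\sigma\cdot p}$ and $0\le\gamma_k<2/(\pi/2+2/\pi)$.

In the second case $T(p)$ is an isometry of $\mathbb C^2$ onto the positive eigenspace of $\mathsf D(p)=\alpha\cdot p+\beta$. So $H_N$ is unitarily equivalent to the projected Dirac–Coulomb operator of [17]. The bounds on $\gamma_k$ describe the whole subcritical range, by Kato's inequality and [9].

Let $H_0=0$ on $\mathbb C$ and $E_N=\inf\operatorname{spec}H_N$.

The channel with $n$ escaping electrons, $0\le n\le N$, has state space $\mathcal H_{\rm pp}(H_{N-n})\otimes\mathcal H_n$ and Hamiltonian $H^{\rm as}_n=H_{N-n}+\sum_j\omega_j$. With $j,k$ running over the escaping electrons, put
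$$I_n^{\rm as}(v)=\sum_j\frac{e^2(N-n)-\gamma}{|v_j|}+\sum_{j<k}\frac{e^2}{|v_j-v_k|},\qquad \mathcal D_n(t)=e^{-itH_n^{\rm as}-i\,{\rm sgn}(t)\log|t|\,I^{\rm as}_n(v)} .$$
Let $\mathcal A$ be the antisymmetrizing projection. The wave operators are
$$\Omega_n^\pm=\operatorname*{s-lim}_{t\to\pm\infty}\tbinom Nn^{1/2}e^{itH_N}\mathcal A\,\mathcal D_n(t).$$
We call $H_N$ *asymptotically complete below $E_*\le\infty$* if these limits exist on $\operatorname{Ran}1(H_n^{\rm as}<E_*)$ and $\bigoplus_n\Omega_n^\pm$ is unitary from the direct sum of these spaces onto $\operatorname{Ran}1(H_N<E_*)$.

### Results

**Theorem 1.** *The Chandrasekhar operator is asymptotically complete at all energies, for every $N$ and $e^2$. The Brown–Ravenhall operator is asymptotically complete*

1. *at all energies, if $e^2(N-1)\le1/15$;*
2. *below $E_N+\frac4{\pi e^2}-\frac N2$, for every $N$ and $e^2$;*
3. *below $E_N+2$, for every $N$, if $e^2\le1/137$.*

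*In these ranges there is no singular continuous spectrum. Eigenvalues in these ranges, counted with multiplicity, can accumulate only at the thresholds $\mu+n$, where $n\ge1$ and $\mu$ is an eigenvalue of $H_{N-n}$.*

Statement 3 covers every subcritical molecule at all excitation energies below the rest energy of an electron–positron pair. This is the regime for which a no-pair model is intended.

Theorem 1 follows from the next two theorems. Let $H_n^0$ be the $n$-electron operator without nuclei and without symmetry restriction, and let $H_n^0(P)$ be its fibre at total momentum $P$.

**Theorem 2.** *Let $0<\Delta\le\infty$. Suppose that $H_n^0(P)$ has no eigenvalue below $n+\Delta$, for $2\le n\le N$ and all $P$. Then the conclusions of Theorem 1 hold below $E_N+\Delta$.*

**Theorem 3.** *Let $n\ge2$. In the Chandrasekhar model $H_n^0(P)$ has no eigenvalue. If it has an eigenvalue $\mathcal E$ in the Brown–Ravenhall model, then $e^2(n-1)>1/15$ and $\mathcal E-n\ge\frac4{\pi e^2}-\frac n2$. If also $e^2\le1/137$, then $\mathcal E-n\ge2$.*

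For Brown–Ravenhall operators outside the ranges 1–3, our result remains conditional on the hypothesis of Theorem 2. Moving nuclei are not treated.

### Previous work

For nonrelativistic particles, completeness is due to Sigal–Soffer [20] for short-range forces, with a new proof by Graf [11]. For Coulomb forces it is due to Dereziński [6] and Sigal–Soffer [21]. These proofs use the quadratic kinetic energy to separate the centre-of-mass motion of each cluster.

For the Brown–Ravenhall operator, Evans, Perry and Siedentop [9] excluded singular continuous spectrum when $N=1$. For several electrons, the known results locate the essential spectrum [13, 19, 17] and describe the bound states below it [19, 18]. See [15] for the Chandrasekhar operator and [16] for other no-pair models.

For non-quadratic kinetic energies, Mourre estimates and their spectral consequences are known for certain classes of $N$-body operators [5, 10, 3]. Completeness is known for charge transfer models, where the scatterers follow prescribed paths [22]. It is also known for a short-range three-body model below the break-up energy, under spectral assumptions [2]; that paper describes the general theory as largely open. To my knowledge, completeness was not known for the operators $H_N$, even for $N=2$.

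### Method

The obstacle is that the velocity of a relativistic cluster is not conserved. Consequently the convexity behind Graf's estimate no longer gives a sign.

We use instead the vector field $|u|^\epsilon u$, where $u=x/t$, paired with the deviation of the momentum from the momentum of velocity $u$. The field is nearly conformal, which gives the kinetic term a sign. It also vanishes fast enough at $u=0$ to make the nuclear force integrable (§5). The Dirac projections produce further terms without a sign, and we remove these by time averaging (§4). Functions of the same observable then control the long-range action of the escaping electrons on the ion (§7).

The general scheme of propagation observables, Deift–Simon operators and asymptotic velocity comes from [4, 20, 11, 6, 7]. The use of a sub-ballistic scale in §7 is inspired by [6, 21], and §8 by the many-body RAGE arguments of [8, 14].

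## 2. Commutator calculus

We work in the full tensor product. Let $\mathcal G=H^{1/2}$, with norm $\|\phi\|_+^2=\sum_i\|\omega_i^{1/2}\phi\|^2$. For operators, $O(\lambda)$ refers to the norm on $L^2$, and $O_+(\lambda)$ to the norm from $\mathcal G$ to $\mathcal G^*$. Put $\rho_{ij}=(1+x_{ij}^2)^{-1/2}$. Fix a smooth radial nondecreasing $\zeta$ on $\mathbb R^3$ with $\zeta=0$ for $|x|\le1$ and $\zeta=1$ for $|x|\ge2$.

A *decomposition* $a=(S;C_1,\dots,C_r)$ partitions the electrons into a possibly empty block $S$, which stays with the nuclei, and nonempty free blocks $C_l$. We put $H_a=H_S+\sum_lH^0_{C_l}$. We write $i\sim j$ if $i\ne j$ lie in the same block. The trivial decomposition, with $r=0$, gives the full operator $H$.

A real smooth function on $\mathbb R^{3N}$ is *$\lambda$-slow*, where $0<\lambda\le1$, if each derivative of order at least one is $O(\lambda)$. Slow functions are uniformly bounded unless stated otherwise.

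We use the following standard facts [12, Ch. 18], treating the other variables as parameters.

* If $m(p_k)$ is a symbol of order $s$ and $\chi$ is $\lambda$-slow, possibly unbounded, then $i[m,\chi]$ has order $s-1$ and seminorms $O(\lambda)$. It equals $\nabla_k\chi\cdot\nabla m$, up to an operator of order $s-2$ controlled by the higher derivatives of $\chi$.
* Operators of order zero are bounded on $\mathcal G$, $L^2$ and $\mathcal G^*$, also with weights $\rho_{ij}^s$.
* (Sharp Gårding.) If $b\ge0$ and $|\partial_x^\alpha\partial_p^\beta b|\le C_{\alpha\beta}\lambda^{|\alpha|}\omega^{1-|\beta|}$, then $\operatorname{Re}b(x,p)\ge-C\lambda$.

We also need the following fact:
$$w_{ij}\omega_i^{-1}\ \text{ and }\ V(x_i)\omega_i^{-1}\ \text{ are bounded on }L^2\text{ and on }\mathcal G^*.\tag{2.1}$$
On $L^2$ this is Hardy's inequality. The adjoint $\omega_i^{-1}w_{ij}$ is bounded on $\mathcal G$ by Kato's inequality $|x|^{-1}\le\frac\pi2|p|$, because it commutes with $p_i+p_j$ and with the remaining momenta. The same argument applies to $V$.

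Let $\mathcal T=T_iT_j$. For $\lambda$-slow $\chi$ we have
$$[\mathcal T,\chi]=\omega_i^{-1}O(\lambda)+\omega_j^{-1}O(\lambda),$$
and the double commutator has the same form with $\lambda^2$. By (2.1), each term of $H$ therefore has commutator $O(\lambda)$ and double commutator $O(\lambda^2)$ with $\chi$. Localizing near each nucleus and using subcriticality, we see that every $H_a$ is semibounded and closed on $\mathcal G$.

**Lemma 2.1.** *Let $\chi$ be $\lambda$-slow and $f\in C_c^\infty(\mathbb R)$.*

(a) *$[H_a,\chi]=O(\lambda)$ and $[[H_a,\chi],\chi]=O(\lambda^2)$. Also $[f(H_a),\chi]$ is $O(\lambda)$ from $L^2$ to $\mathcal G$. Here $\chi$ may be unbounded.*

(b) *If $\phi\in\operatorname{Ran}1(H_a\le E)$ and $0\le s\le1$, then $\|\rho_{ij}^s\chi\phi\|_+\le C_E\|\rho_{ij}^s\chi\phi\|+O(\lambda)\|\phi\|$, with $C_E$ independent of $\chi$.*

(c) *If all distances occurring in $H_a-H_b$ are at least $c/\lambda$ on $\operatorname{supp}\chi$, then $\chi f(H_a)-f(H_b)\chi$ is $O(\lambda)$ from $L^2$ to $\mathcal G$.*

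(d) *$c\|\rho_{ij}^{1/2}\phi\|^2\le\langle\phi,W_{ij}\phi\rangle\le C\|\rho_{ij}^{1/2}\phi\|_+^2$.*

(e) *If $J\in C_c^\infty$ is supported in $\{u_i\ne u_j\}$, then $(W_{ij}-w_{ij})J(x/t)=O(t^{-2})$ for large $t$. If it is supported in $\{u_i\ne0\}$, then $(V_i+\gamma/|x_i|)J(x/t)=O(t^{-2})$.*

*Proof.* (a) The first two bounds were shown above. The third follows from the Helffer–Sjöstrand formula.

(b) By (a) for $\rho_{ij}^{-s}$, the operator $\rho_{ij}^sf(H_a)\rho_{ij}^{-s}$ is bounded from $L^2$ to $\mathcal G$. Take $f=1$ on the spectrum up to $E$, and write $\chi\phi=f(H_a)\chi\phi+[\chi,f(H_a)]\phi$.

(c) For the pairs concerned, $W_{ij}\chi=\mathcal T^*w_{ij}\chi\mathcal T+\mathcal T^*w_{ij}[\mathcal T,\chi]=O(\lambda)$. The nuclear terms are treated likewise. Thus $\chi H_a-H_b\chi=O(\lambda)$, and the Helffer–Sjöstrand formula applies.

(d) Use $\phi=\mathcal T^*\mathcal T\phi$, the weighted bounds on $\mathcal T$ and $\mathcal T^*$, and $\rho_{ij}\le w_{ij}\le\rho_{ij}(1+w_{ij})$.

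(e) Take cutoffs $J_1,J_2$ of the same type, with $J_1J=J$ and $J_2J_1=J_1$. The function $J_2w_{ij}$ is $t^{-2}$-slow, so $\mathcal T^*J_2w_{ij}\mathcal T=J_2w_{ij}+O(t^{-2})$. For the rest use $(1-J_2)\mathcal TJ=(1-J_2)[[\mathcal T,J_1],J_1]J$. The same proof works for $V_i$. ∎

**Domains.** Let $A=\operatorname{Re}\sum_kG_k(x)\cdot p_k+L(x)$ have real coefficients that are bounded with all derivatives. Suppose $[H_a,A]=O_+(\mu)$ on Schwartz functions. The group $e^{isA}$ preserves Schwartz space and is strongly continuous on $\mathcal G$ and $\mathcal G^*$. Hence $e^{-isA}H_ae^{isA}:\mathcal G\to\mathcal G^*$ is strongly $C^1$ in $s$, and the Helffer–Sjöstrand formula gives
$$\|[f(H_a),A]\|_{\mathcal G^*\to\mathcal G}\le C_f\,\mu.\tag{2.2}$$
In particular $Af(H_a)$ maps $L^2$ into $\mathcal G$, and the commutator identities below are valid on states of bounded energy (cf. [1]).

Call such an $A$ *$\lambda$-admissible* if $\lambda$ is small and:

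* the first derivatives of $G$ and $L$ are uniformly bounded and $\lambda$-slow;
* $G_i=G_j$ where $x_i=x_j$;
* $G_k$, $\nabla_kG$ and $\nabla_kL$ vanish for $|x_k|\le c/\lambda$.

**Lemma 2.2.** *Let $A$ be $\lambda$-admissible. Put $M_{ij}=\nabla_i(G_i-G_j)$ and $c_i=|\nabla_iG|+|\nabla_iL|$. Then $[H_a,A]=O_+(1)$, and*
$$i[H_a,A]=\operatorname{Re}\sum_kv_k\cdot\Big(\sum_l(\nabla_kG_l)p_l+\nabla_kL\Big)+e^2\sum_{i<j,\ i\sim j}\rho_{ij}^3\,x_{ij}\cdot M_{ij}x_{ij}+\mathcal R .$$
*If $\phi,\phi'$ are unit vectors of energy at most $E$, each for some decomposition, then*
$$|\langle\phi',\mathcal R\phi\rangle|\le C\sum_{i\sim j}\|c_i^{1/2}\rho_{ij}\phi'\|\,\|c_i^{1/2}\rho_{ij}\phi\|+C\lambda^{1/4}.$$

*Proof.* The kinetic energy gives the first term, up to $O_+(\lambda)$.

Fix a pair and drop its indices. Then
$$i[W,A]=\mathcal T^*w^3(G_i-G_j)\cdot x_{ij}\,\mathcal T+2\operatorname{Re}\mathcal T^*w\,i[\mathcal T,A].$$
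Taylor's formula gives $w^3(G_i-G_j)\cdot x_{ij}=w^3x_{ij}\cdot M_{ij}x_{ij}+O(\lambda)$. The symbolic calculus gives
$$i[\mathcal T,A]=\sum c(x)\,m(p)+\omega_i^{-1}O_+(\lambda)+\omega_j^{-1}O_+(\lambda).$$
In the finite sum, $c$ is a component of $\nabla_kG$ or $\nabla_kL$ with $k\in\{i,j\}$, and $m$ is a component of $p_l\otimes\nabla_{p_k}\mathcal T$ or $\nabla_{p_k}\mathcal T$. Note that $\omega_km=O_+(1)$. Also $\mathcal T^*m+m^*\mathcal T=0$, because $\mathcal T^*\mathcal T=1$.

By (2.1), the pair contributes $\sum cX+O_+(\lambda)$ to $\mathcal R$. Each $X$ is a component of one of
$$\mathcal T^*wm+m^*w\mathcal T,\qquad \mathcal T^*w^3x_{ij}\otimes x_{ij}\mathcal T-\rho^3x_{ij}\otimes x_{ij}.$$
We claim that $\rho^{-1}X\rho^{-1}=O_+(1)$. Split the singular function of $x_{ij}$ into a compactly supported part and a smooth symbol $w_1$ of order $-1$. The compact part is covered by (2.1) and Kato's inequality. For the smooth part,
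$$\mathcal T^*w_1m+m^*w_1\mathcal T=[\mathcal T^*,w_1]m+[m^*,w_1]\mathcal T,\qquad \mathcal T^*w_1\mathcal T-w_1=[\mathcal T^*,w_1]\mathcal T .$$
These commutators carry the decay $\rho^2$ of $\nabla w_1$. This proves the claim.

Factor $c=c'c''$ with $c'=(c^2+\lambda)^{1/4}$. Both factors are $\lambda^{3/4}$-slow and bounded by $|c|^{1/2}+\lambda^{1/4}$. By (2.1), $cX=c'Xc''+O_+(\lambda^{3/4})$. Lemma 2.1(b) now gives the asserted bound.

The same expansion shows $[V_k,A]=O_+(\lambda)$. Indeed $|G_k|\le C|x_k|$, and all coefficients that occur vanish for $|x_k|\le c/\lambda$. ∎

## 3. Electrons do not bind each other: proof of Theorem 3

Let $H_n^0(P)\psi=\mathcal E\psi$ with $\psi\neq0$. Put $q=P/n$, $\omega_q=\omega(q)$ and $\Psi=T_1\cdots T_n\psi$. Convexity gives $\mathcal E\ge n\omega_q$. Choose the third axis parallel to $P$, and let $\perp$ denote the first two components.

We use two vector fields: $Y(p)=p-q$, and $Y(p)=p_\perp$. In both cases the flow $\dot p_i=Y(p_i)$ acts by dilations in the fibre. It preserves the form domain, and its generator has a form-bounded commutator with $H_n^0(P)$. So the virial theorem applies [1].

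Add to the generator the Hermitian multiplier $\sum_j iT_j^*(Y\cdot\nabla T)(p_j)$, which is bounded on the form domain. This replaces $Y\cdot\nabla T$ by $(1-TT^*)Y\cdot\nabla T=\mathsf KT$. In the Chandrasekhar model $\mathsf K=0$. In the Brown–Ravenhall model, differentiating $\mathsf DT=\omega T$ gives
$$\mathsf K(p)=\frac{[\alpha\cdot Y(p),\mathsf D(p)]}{4\omega^2}=-\mathsf K(p)^*.$$
The virial identity reads
$$\mathsf k+\tfrac12\mathsf w+\mathsf r=0,\tag{3.1}$$
where
$$\mathsf k=\sum_i\langle\Psi,v_i\cdot Y(p_i)\Psi\rangle,\qquad \mathsf w=e^2\sum_{i\ne j}\langle\Psi,\tilde w(x_{ij})\Psi\rangle,\qquad \mathsf r=2e^2\sum_{i\ne j}\operatorname{Re}\langle\Psi,w_{ij}\mathsf K_i\Psi\rangle .$$
Here $\tilde w=|x|^{-1}$ for the first field and $\tilde w=x_\perp^2|x|^{-3}$ for the second. One-particle inequalities apply to the $(i,j)$ term in the coordinates $x_{kj}$, $k\neq j$, whose conjugate momenta are the $p_k$.

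**Step 1: the field $p-q$.** Let $\vartheta$ be the angle between $(p,1)$ and $(q,1)$ in $\mathbb R^4$. Since $\sum_i(p_i-q)=0$, we may replace $v\cdot Y$ in $\mathsf k$ by
$$k(p)=(v(p)-v(q))\cdot(p-q)=(\omega+\omega_q)(1-\cos\vartheta).$$
Thus $\mathsf k>0$, which settles the Chandrasekhar case.

In the other model $\mathsf K=[\mathsf D(p),\mathsf D(q)]/4\omega^2$ has norm $\omega_q\sin\vartheta/2\omega$. Hence
$$|p|\,\|\mathsf K\|^2\le\frac b4\,k(p),\qquad b=\frac{\omega_q^2}{1+\omega_q}\le\omega_q-\frac12 .$$
By (3.1) and the inequalities of Cauchy–Schwarz and Kato,
$$(\mathsf k+\tfrac12\mathsf w)^2\le\tfrac\pi2e^2nb\,\mathsf k\mathsf w.\tag{3.2}$$
The left side is at least $2\mathsf k\mathsf w$. Therefore $4/(\pi e^2)\le nb\le\mathcal E-n/2$, as asserted.

**Step 2: a bound independent of $n$.** We claim that, for the same field,
$$|\mathsf r|\le0.49\,(\omega_q+|q|)\,\mathsf w.\tag{3.3}$$
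The kernel of $\omega^{-2}$ is $e^{-|x|}/4\pi|x|$. So the kernel of $\mathsf K$ has norm at most
$$(\omega_q+|q|)\frac{\varphi(|x|)}{8\pi|x|^3},\qquad\varphi(z)=z(1+z)e^{-z}.$$
Apply the Schur test to $2\operatorname{Re}|x|^{-1}\mathsf K=[|x|^{-1},\mathsf K]$, using
$$2|\Psi(x)||\Psi(y)|\le\frac{|x|}{|y|}|\Psi(x)|^2+\frac{|y|}{|x|}|\Psi(y)|^2 .$$
In the variables $r=|x|$, $s=|y|/r$, $z=|x-y|/r$, the claim reduces to
$$\frac14\int_0^\infty\frac{|1-s|}s\int_{|1-s|}^{1+s}\frac{\varphi(rz)}{z^2}\,dz\,ds\le0.49\qquad(r>0).$$

The maximum of $\varphi$ is at $z=(1+\sqrt5)/2$ and is less than $0.85$. So the part $s<1$ of the double integral is at most $0.85\cdot2\log2<1.18$.

The part $s>1$ equals $\int\varphi(rz)z^{-2}\iota(z)\,dz$, where $\iota(z)=\int_{\max(1,z-1)}^{z+1}(1-s^{-1})\,ds$. The function $\iota$ is bounded by $z^2/2$ on $(0,1)$, by $z/2$ on $(1,2)$, and by $2-2/z$ on $(2,\infty)$. Hence
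$$\int\iota^2z^{-3}dz\le\tfrac18+\tfrac14\log2+\tfrac{11}{48}<0.53 .$$
Since $\int\varphi^2\,dz/z=9/8$, Cauchy–Schwarz bounds this part by $0.78$. This proves (3.3).

Now suppose $e^2\le1/137$ and $\mathcal E-n<2$. Step 1 forces $n\ge345$. Since $\omega_q\le1+2/n$, we get $b\le0.51$ and $\omega_q+|q|\le1+2.12/\sqrt n$. By (3.1) and (3.3), $\mathsf k/\mathsf w\le1.04/\sqrt n-0.01$, so $n\mathsf k/\mathsf w\le27.1$. Then (3.2) gives
$$\tfrac14\le\tfrac\pi2\cdot0.51\cdot27.1/137<0.16,$$
a contradiction.

**Step 3: the field $p_\perp$.** We first prove, for functions on $\mathbb R^3$,
$$|\langle\xi,|x|^{-1}\Psi\rangle|\le\|\omega^{1/2}\xi\|\Big(4.8\,\|\omega^{-1/2}p_\perp\Psi\|+4.4\,\|\tilde w^{1/2}\Psi\|\Big).\tag{3.4}$$
Write $x=(y_1,y_2,y_3)$. Put $\Sigma_sx=(y_1+sy_3,y_2,y_3)$ and $\theta=y_3(y_1+y_3)/|x|^2$. These shears preserve volume, and $\|\Sigma_s^{\pm1}\|\le1.62$ for $0\le s\le1$. We have
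$$\Psi=(1-\theta)\Psi+\theta\,\Psi\circ\Sigma_1-\theta y_3\int_0^1(\partial_1\Psi)\circ\Sigma_s\,ds .$$
Moreover,
$$|1-\theta|\,|x|^{-1/2}\le\sqrt2\,\tilde w^{1/2},\qquad|\theta|\,|x|^{-1/2}\le1.62^{3/2}\,\tilde w^{1/2}\circ\Sigma_1 .$$
By Kato's inequality, the first two terms give the constant $(\sqrt2+1.62^{3/2})\sqrt{\pi/2}<4.4$.

The function $\theta y_3/|x|$ is bounded by $\sqrt2$, and its gradient by $3\sqrt2/|x|$. By Hardy's inequality its multiplier norm on $H^1$ is at most $7\sqrt2$. By interpolation its norm on $H^{1/2}$ is at most $\sqrt{14}$. So the third term gives the constant $\sqrt{14\cdot1.62}<4.8$. This proves (3.4).

For $Y=p_\perp$ we have $v\cdot Y=p_\perp^2/\omega$ and $\|\mathsf K\|\le|p_\perp|/2\omega$. Taking $\xi=\mathsf K_i\Psi$ in (3.4) gives
$$|\mathsf r|\le\big(4.8+\tfrac12\,4.4^2\big)e^2(n-1)\,\mathsf k+\tfrac12\mathsf w .$$
The constant in brackets is less than $15$. This contradicts (3.1) if $e^2(n-1)\le1/15$. ∎

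## 4. Time averages of close encounters

From now on we assume the hypothesis of Theorem 2 and fix a finite $E<E_N+\Delta$. A vector is *$a$-regular* if it lies in $\operatorname{Ran}1(H_a\le E)$ and is antisymmetric in the electrons of $S$.

Adding a slow electron far away gives the elementary half of the HVZ theorem [15, 17]:
$$E_N\le E_{N-n}+n.\tag{4.1}$$
So everything below also applies to the ion $H_{N-n}$, with $E-n$ in place of $E$.

For a set $C$ of $n\geq 2$ electrons with total momentum $P_C$, define the internal energy
$$h_C=H_C^0-n\,\omega(P_C/n).$$
It commutes with $H_C^0$. By convexity, its kinetic part lies between $0$ and $\frac1n\sum_{k<l}(v_k-v_l)\cdot(p_k-p_l)$. Also $|v_k-v_l|\le2|p_k-p_l|/(\omega_k+\omega_l)$. With Lemma 2.1(d) this gives, for distinct $i,j\in C$,
$$c\|\rho_{ij}^{1/2}\xi\|^2\le\langle\xi,h_C\xi\rangle\le C\sum_{k\ne l\in C}\Big(\|(\omega_k+\omega_l)^{-1/2}(p_k-p_l)\xi\|^2+\|\rho_{kl}^{1/2}\xi\|_+^2\Big).\tag{4.2}$$

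Given a block $C$, an electron $i\in C$ and a length $L\ge1$, we use a partition of unity $\sum_{i\in D\subset C}\chi_D^2=1$. It is obtained by normalizing the functions
$$\sum_{m=1}^N\ \prod_{k\in D}\Big(1-\zeta\Big(\frac{x_{ki}}{8^mL}\Big)\Big)\prod_{k\in C\setminus D}\zeta\Big(\frac{x_{ki}}{4\cdot8^mL}\Big).$$
This is possible because one of the intervals $(8^mL,8^{m+1}L)$ contains none of the $|x_{ki}|$. Each $\chi_D$ is $L^{-1}$-slow and symmetric in $C\setminus D$. On its support, $D$ has diameter $O(L)$ and distance at least $L$ from $C\setminus D$.

A bar denotes the average over $s\in[0,\tau]$ under the relevant time-independent dynamics. For example, $\overline X=\tau^{-1}\int_0^\tau e^{isH_a}Xe^{-isH_a}ds$.

**Lemma 4.1.** *Let $i\ne j\in C$, $\Delta'<\Delta$, $\delta>0$ and $\Pi=1(H_C^0\le|C|+\Delta')$. For all large $\tau$, the averages under $H_C^0$ satisfy*
$$\Pi\,\overline{\rho_{ij}}\,\Pi\le\delta,\qquad\Pi\,\overline{\rho_{ij}^2}\,\Pi\le\delta\,h_C.$$

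*Proof.* Write $\rho=\rho_{ij}$. If the average of a bounded operator is small for one $\tau_0$, it is small for all large $\tau$, by subdividing the interval.

We prove the first bound by induction on $|C|$, starting from
$$\rho\le L^{-1}+\sum_{j\in D\ne C}\chi_D\rho\chi_D+\chi_C^2 .$$
Take $f\in C_c^\infty(-\infty,|C|+\Delta)$ with $0\le f\le1$ and $f(H_C^0)\Pi=\Pi$. Put $H'=H_D^0+H^0_{C\setminus D}$. For unit $\phi\in\operatorname{Ran}\Pi$ and $s\le\tau_0$, Lemma 2.1(c) gives
$$\chi_De^{-isH_C^0}\phi=e^{-isH'}f(H')\chi_D\phi+O(L^{-1}).$$
On the range of $f(H')$, the operator $H_D^0-|D|$ is bounded by a constant less than $\Delta$. So the middle sum has small average if we first choose $\tau_0$ by induction and then take $L$ large.

The operator $f(H_C^0)\chi_C^2f(H_C^0)$ is compact in each fibre and vanishes for large $|P|$. It is norm continuous in $P$, by Lemma 2.1(a) for linear $\chi$. By the hypothesis and the RAGE theorem, its average tends to zero in norm in every fibre. These norms decrease along $\tau=2^k$, so the convergence is uniform by Dini's theorem. This proves the first bound.

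For the second, put $h=h_C$ and $r=L+\rho^{-1}$. We have
$$[[h,r^{-1}],r^{-1}]=r^{-2}[[h,r],r]r^{-2},$$
and $[[h,r],r]$ is bounded independently of $L$. With (4.2) this gives
$$c\langle\phi,\rho r^{-2}\phi\rangle\le\langle r^{-1}\phi,hr^{-1}\phi\rangle\le\|h\phi\|^2+C\|r^{-2}\phi\|^2 .$$
Since $r^{-4}\le L^{-1}\rho r^{-2}$, a large fixed $L$ yields $\rho^3\le Ch^2$ on $\operatorname{Ran}\Pi$.

Thus $X=\Pi\overline{\rho^3}\Pi$ satisfies $X\le Ch^2$ for every $\tau$, and $\|X\|\to0$ as $\tau\to\infty$. The square root is operator monotone, so
$$X\le\|X\|^{1/2}X^{1/2}\le C\|X\|^{1/2}h .$$
Finally use $\rho^2\le\delta'\rho+\rho^3/\delta'$ with small $\delta'$, and $\rho\le Ch$. ∎

**Lemma 4.2.** *Let $i\sim j$ in $a$, and let $\chi=\chi(x_i)$ be $\lambda$-slow and supported in $|x_i|\ge c/\lambda$. Form the partition $\chi_D$ in the block of $i$ with $L=\lambda^{-1/2}$. Given $\delta>0$, for all large $\tau$, independently of $\lambda$, and all $a$-regular unit vectors $\phi$,*
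$$\overline{\|\rho_{ij}^{1/2}\chi\phi\|^2}\le\delta\,\overline{\|\chi\phi\|^2}+C_\tau\lambda^{1/2},\tag{4.3}$$
$$\overline{\|\rho_{ij}\chi\phi\|^2}\le\delta\sum_{D\ni j}\overline{\langle\chi_D\chi\phi,h_D\chi_D\chi\phi\rangle}+C_\tau\lambda^{1/2}.\tag{4.4}$$

*Proof.* Insert $\sum\chi_D^2=1$. The terms with $j\notin D$ are $O(\lambda^{1/2})$.

For the other terms, let $b$ be obtained from $a$ by making $D$ a separate free block. Choose $f\in C_c^\infty(-\infty,E_N+\Delta)$ equal to $1$ on the spectrum of $H_a$ up to $E$. By Lemma 2.1(c), in $\mathcal G$,
$$\chi_D\chi e^{-isH_a}\phi=e^{-isH_b}\xi_D+O(\lambda^{1/2}),\qquad\xi_D=f(H_b)\chi_D\chi\phi .$$
The vector $\xi_D$ is antisymmetric in $S\setminus D$. On such vectors $H_b-H_D^0\ge E_N-|D|$, by (4.1). So $\xi_D\in\operatorname{Ran}1(H_D^0\le|D|+\Delta')$ for a fixed $\Delta'<\Delta$.

Now apply Lemma 4.1. The norm and $h_D$ are conserved by $e^{-isH_b}$, so the resulting right-hand sides may be replaced by their time averages. ∎

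## 5. The propagation estimate

Let $t$ be large, and put $u_i=x_i/t$ and $\mathbf D=\partial_t+i[H_a,\cdot\,]$. We write $\approx$, $\preceq$ and $\succeq$ for relations that hold up to $O(t^{-\kappa})$ for some $\kappa>0$, uniformly over the unit vectors considered. Such errors are integrable against $dt/t$.

The function $|v|^2=1-\omega^{-2}$ is concave in $\omega$. Bound it by its tangent line at $\omega=C_E^2$ and use Lemma 2.1(b). This gives $\nu<1$ such that
$$\|v_i\chi\phi\|^2\le\nu^2\|\chi\phi\|^2+O(\lambda)\tag{5.1}$$
for regular unit $\phi$ and $\lambda$-slow $\chi$. We take one $\nu$ for all decompositions and ions. It may be increased freely.

Fix $\nu<\nu_1<\nu_2<\nu_3<\nu_4<1$ and $M\ge2$. Put $\mathbb B=\{|u|<\nu_3\}$ and $\epsilon=(1-\nu_4)/4$. Choose:

* a smooth $\eta(|u|)\geq 0$, supported in $\nu_1\le|u|\le M+1$, nondecreasing for $|u|\le1$, and equal to $1$ for $\nu_2\le|u|\le M$;
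* a smooth radial $\chi_0$, equal to $1$ on $\mathbb B$ and supported in $|u|<\nu_4$;
* $q\in C_c^\infty$ with $q(u)=u/\sqrt{1-u^2}$ for $|u|\le\nu_4$.

Thus $v(q(u))=u$ for $|u|\le\nu_4$. Put $\pi=p-q(u)$. For these $u$ we have $\omega(v-u)=\pi-u\,(\omega(p)-\omega(q))$. Therefore
$$(v-u)\cdot\pi\ge(1-\nu_4)\frac{|\pi|^2}\omega,\qquad|v-u|\le\frac{2|\pi|}\omega.\tag{5.2}$$

With $\hat u=u/|u|$, the derivative of $|u|^\epsilon u$ is $|u|^\epsilon\mathsf M$, where $\mathsf M=1+\epsilon\,\hat u\otimes\hat u$. Let $\ell_0$ be the radial function on $|u|\le\nu_4$ with $\ell_0(0)=0$ and $\nabla\ell_0=|u|^\epsilon\mathsf Mq$. Define
$$\sigma=\zeta(\sqrt t\,u)\chi_0|u|^{\epsilon/2},\qquad\ell=\zeta(\sqrt t\,u)^2\chi_0^2\ell_0,\qquad F_0(u)=\int_0^{|u|}\eta^2,$$
$$\Phi(t)=\sum_i\Big(\ell(u_i)-\operatorname{Re}\sigma_i^2u_i\cdot p_i+C_1F_0(u_i)\Big),$$
$$\mathcal Q_t(\phi)=\sum_i\Big(\|\omega_i^{-1/2}\pi_i\sigma_i\phi\|^2+\|\eta_i\phi\|^2\Big)+\sum_{i\sim j}\|\rho_{ij}^{1/2}\sigma_i\phi\|^2 .$$

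**Proposition 5.1.** *There are $C_1,\tau,c>0$ such that, for $a$-regular unit vectors $\phi$,*
$$\langle\phi,-t\,\mathbf D\overline\Phi\,\phi\rangle\succeq c\,\overline{\mathcal Q_t(\phi)}.$$

*Proof.* The operator $t\Phi$ is $t^{-1/2}$-admissible, so Lemma 2.2 applies.

Terms in which $\zeta$ is differentiated are $O_+(t^{-\epsilon/2})$. The explicit terms in which $\chi_0$ is differentiated are supported where $\eta=1$. By Lemma 2.1(b), their size is $\preceq C_2\sum_i\|\eta_i\phi\|^2$, with $C_2$ independent of $C_1$.

The other explicit terms of $-t\mathbf D\Phi$ are
$$\operatorname{Re}\sum_i\sigma_i^2(v_i-u_i)\cdot\mathsf M_i\pi_i+C_1\operatorname{Re}\sum_i\eta_i^2(|u_i|-\hat u_i\cdot v_i)+e^2\sum_{i<j,\ i\sim j}\sigma_i^2\rho_{ij}^3\,x_{ij}\cdot\mathsf M_ix_{ij}.$$

By (5.2), each symbol in the first sum is at least $\frac12(1-\nu_4)\sigma^2|\pi|^2/\omega$. The sharp Gårding inequality turns this into an operator bound.

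By (5.1), the second sum contributes $\succeq C_1(\nu_1-\nu)\sum_i\|\eta_i\phi\|^2$. Fix $C_1$ with $C_1(\nu_1-\nu)>C_2$.

In the third sum use $\mathsf M\ge1$, $\rho_{ij}^3x_{ij}^2\ge\rho_{ij}-\rho_{ij}^2$, and $\sigma_i^2\rho_{ij}\approx\sigma_j^2\rho_{ij}$.

In the remainder $\mathcal R$ we have $c_i\preceq C(\sigma_i^2+\eta_i^2)$. Altogether,
$$\langle\phi,-t\mathbf D\Phi\,\phi\rangle\succeq2c\,\mathcal Q_t(\phi)-C\sum_{i\sim j}\big(\|\rho_{ij}\sigma_i\phi\|^2+\|\rho_{ij}\eta_i\phi\|^2\big).$$

Average this inequality, and apply (4.3) to $\eta_i$ and (4.4) to $\sigma_i$. On $\operatorname{supp}\chi_D$ the set $D$ has diameter $O(t^{1/4})$. So there $\sigma_i\approx\sigma_k$ and $q(u_k)\approx q(u_l)$ for $k,l\in D$. Writing $p_k-p_l=\pi_k-\pi_l+q(u_k)-q(u_l)$ in (4.2), and using Lemma 2.1(b), we get
$$\langle\chi_D\sigma_i\phi,h_D\chi_D\sigma_i\phi\rangle\preceq C\mathcal Q_t(\phi).$$
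The constant $C$ is independent of $\delta$ and $\tau$. Taking $\delta$ small absorbs the negative terms. ∎

Let $I$ be real, smooth, bounded with all derivatives, and symmetric in the variables of $S$. Let $U(t)$ be the propagator of $H_a+t^{-1}I(x/t)$, with $U(1)=1$.

**Corollary 5.2.** *Let $f\in C_c^\infty(-\infty,E)$, let $\psi$ be antisymmetric in $S$, and put $\phi_t=f(H_a)U(t)\psi$. Then*
$$\int^\infty\mathcal Q_t(\phi_t)\frac{dt}t\le C\|\psi\|^2 .$$

*Proof.* The operator $f(H_a)^*\overline\Phi f(H_a)$ is uniformly bounded, and its commutator with $t^{-1}I(u)$ is $O(t^{-2})$. Integrating Proposition 5.1 gives the bound for $\overline{\mathcal Q_t(\phi_t)}$. The bar can be removed because $\mathcal Q_t(e^{-isH_a}\phi_t)\approx\mathcal Q_{t+s}(\phi_{t+s})$ for $0\le s\le\tau$. ∎

## 6. Asymptotic clustering

Call a real $J\in C_c^\infty(\mathbb B^N)$ *adapted to $a$* if:

* $J$ is symmetric within each block;
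* $\nabla_kJ=0$ when $u_k$ is near $0$;
* on $\operatorname{supp}J$, electrons in different blocks have $u_i\ne u_j$, and $u_j\ne0$ for $j\notin S$.

Call a function $I$ as in §5 *matched to $J$* if near $\operatorname{supp}J$ it equals
$$I_a(u)=\sum_{i<j,\ i\not\sim j}\frac{e^2}{|u_i-u_j|}-\sum_{j\notin S}\frac\gamma{|u_j|}.$$

**Proposition 6.1.** *Let $J$ be adapted, $I$ matched to $J$, and $f\in C_c^\infty(-\infty,E)$ real. If $\psi\in\mathcal H_N$ and $\psi'$ is antisymmetric in $S$, then the following limits exist:*
$$\lim_{t\to\infty}U(t)^*J(u)f(H)e^{-itH}\psi,\qquad\lim_{t\to\infty}e^{itH}\mathcal AJ(u)f(H_a)U(t)\psi' .$$

*Proof.* Put
$$Y_k=q'(u_k)^{-1}\nabla_kJ,\qquad\tilde J=J(u)+\operatorname{Re}\sum_kY_k(u)\cdot\pi_k .$$
Then $Y_i=Y_j$ where $u_i=u_j$, and $t\tilde J$ is $t^{-1}$-admissible. Choose a real $f_1\in C_c^\infty(-\infty,E)$ with $f_1f=f$. For unit $\psi,\psi'$, put $\phi_t=f(H)e^{-itH}\psi$ and $\phi_t'=f_1(H_a)U(t)\psi'$.

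By Lemma 2.1(e) and (2.2), $(H-H_a-t^{-1}I)\tilde Jf(H)=O(t^{-2})$. Hence
$$t\frac d{dt}\langle\phi_t',\tilde J\phi_t\rangle\approx\big\langle\phi_t',\,t(\partial_t\tilde J+i[H,\tilde J])\phi_t\big\rangle .$$
We claim that the modulus of the right side is $\preceq C\mathcal Q_t(\phi_t')^{1/2}\mathcal Q_t(\phi_t)^{1/2}$, each $\mathcal Q_t$ being taken for its own dynamics.

Apply Lemma 2.2. The coefficients satisfy $c_i\le C\sigma_i^2$. This bounds the interaction terms for pairs within a block of $a$. For the other pairs, $\rho_{ij}=O(1/t)$ on $\operatorname{supp}J$.

By the choice of $Y$, the kinetic terms linear in $v_k-u_k$ cancel. What remains is a sum of components of $(v_l-u_l)\,c(u)\,\pi_k$. Here $c\in C_c^\infty(\mathbb B^N)$ vanishes near $u_k=0$ and near $u_l=0$. Take $c'$ of the same type with $c'c=c$, and put $\xi=(v_l-u_l)c'\phi_t'$. The modulus of such a term is
$$\preceq\|\omega_k^{1/2}\xi\|\,\|\omega_k^{-1/2}\pi_kc\,\phi_t\| .$$
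The second factor is $\preceq C\mathcal Q_t(\phi_t)^{1/2}$, because $c/\sigma_k$ is a fixed smooth function for large $t$. For the first factor,
$$\|\omega_k^{1/2}\xi\|\le C\|\xi\|+\|\omega_k^{-1/2}\pi_k\xi\| .$$
Both terms are $\preceq C\mathcal Q_t(\phi'_t)^{1/2}$. For $\|\xi\|$ this follows from (5.2) and Gårding's inequality. In the other term, commute the bounded operator $v_l-u_l$ to the left. This proves the claim.

By Corollary 5.2 and Cauchy–Schwarz, $U(t)^*f_1(H_a)\tilde Jf(H)e^{-itH}\mathcal A$ and its adjoint converge strongly.

It remains to replace $\tilde J$ by $J$. In either direction, the resulting difference $d(t)$ of vectors satisfies $\|d(t)\|^2\preceq C\mathcal Q_t$ and $\|d'(t)\|=O(1/t)$. So $d$ is square integrable and Lipschitz as a function of $\log t$, and therefore tends to zero. Lemma 2.1(c) removes $f_1$. ∎

We say that a family $\phi_t$ *concentrates on* a compact set $K$ if $F(u)\phi_t\to0$ for every bounded continuous $F$ vanishing on $K$. Let $Z_a$ be the set of $u\in\mathbb B^N$ such that $u_i=0$ exactly for $i\in S$, and $u_i=u_j$ exactly when $i,j$ lie in the same block.

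Near any point of $Z_a$ there is an adapted cutoff of product form. Take small disjoint closed balls around $0$ and around the values of the free blocks. Put $J=\prod_kj_k(u_k)$, where $j_k$ depends only on the block of $k$, is supported in its ball, and equals $1$ near the centre. We call these *product cutoffs*.

**Proposition 6.2.** *The space $\mathcal H_N\cap\operatorname{Ran}1(H<E)$ is the closed span of vectors $\psi=f(H)\psi$, $f\in C_c^\infty(-\infty,E)$, with the following property. There are a decomposition $a$ whose free blocks are single electrons, a product cutoff $J$, a compact $K\subset Z_a\cap\{J=1\}$ and a constant $c$, such that, with $\psi_t=e^{-itH}\psi$,*
$$\psi_t-c\,\mathcal AJ(u)\psi_t\to0,\qquad J(u)\psi_t\text{ concentrates on }K.\tag{6.1}$$

*Proof.* *Asymptotic velocity.* Apply Proposition 6.1 to the trivial decomposition with $I=0$. It shows that $e^{itH}J(u)e^{-itH}$ converges strongly on this space for every symmetric adapted $J$. By Lemma 2.1(a), the limit commutes with $H$.

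Take $J=\prod_kj(u_k)$, where $0\le j\le1$ and $j=1$ for $|u|\le\nu_2$. Then
$$1-J\le\sum_k\big(\eta_k^2+\zeta(2u_k/M)^2\big).$$
Lemma 2.1(a) and Duhamel's formula give $\limsup_t\|\zeta(2u_k/M)\psi_t\|\le C\|\psi\|/M$. Corollary 5.2 gives $\liminf_t\sum_k\|\eta_k\psi_t\|^2=0$. Since $M$ is arbitrary, the limit for this $J$ is the identity. So $\psi_t$ concentrates on $\{\max_k|u_k|\le\nu_2\}$.

Symmetric adapted functions form an algebra that separates the permutation orbits in this set. By Stone–Weierstrass, the limits define a projection-valued measure on the space of orbits, commuting with $H$.

The sets $Z_a$ are $\sigma$-compact and cover $\mathbb B^N$. It therefore suffices to consider $\psi$ for which $\psi_t$ concentrates on the orbit of a compact $K\subset Z_a\cap\{J=1\}$, with $J$ a product cutoff. The distinct permutations of $J$ sum to $1$ on that orbit. This gives (6.1).

*No moving clusters.* Suppose a free block $C$ contains two electrons $i,j$. Choose $I$ matched to $J$. By Proposition 6.1 there is $\psi'$ such that $\phi_t=f_1(H_a)U(t)\psi'$ satisfies $\phi_t-J\psi_t\to0$. Put $y(t)=\langle\phi_t,h_C\phi_t\rangle$.

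By concentration and Lemma 2.1(b), $\|(1-J)\phi_t\|_+\to0$. Also $(q(u_k)-q(u_l))\phi_t\to0$ for $k,l\in C$. So (4.2) gives $y(t)\le C\mathcal Q_t(\phi_t)+o(1)$. By Corollary 5.2, $\liminf y=0$.

On the other hand, $h_C$ commutes with $H_a$, and $[h_C,I(u)]=O(1/t)$. Hence $y'=O(t^{-2})$, and therefore $y(t)\le C/t$. By (4.2),
$$\langle\phi_t,t\rho_{ij}\phi_t\rangle\le C .$$
But $t\rho_{ij}=(t^{-2}+|u_i-u_j|^2)^{-1/2}$, and $\phi_t$ concentrates where $u_i=u_j$. This forces $\phi_t\to0$, so $\psi=0$. ∎

## 7. Decoupling the ion from the escaping electrons

Let the free blocks of $a$ be $n$ single electrons, and write $u=(u',u'')$, with $u'$ the variables of $S$. For a product cutoff $J=J'(u')J''(u'')$, take slightly larger product cutoffs $J_1',J_1''$ and put
$$I_0(u'')=J_1''\,I_a(0,u''),\qquad I_1(u)=J_1'J_1''\,\big(I_a(u)-I_a(0,u'')\big).$$
Then $I=I_0+I_1$ is matched to $J$. Moreover $I_1\in C_c^\infty(\mathbb B^N)$ and $|I_1|\le C|u'|$. Let $U$ and $U_0$ be the propagators belonging to $I$ and $I_0$. In this section all vectors are antisymmetric in $S$.

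**Proposition 7.1.** *Let $\{U_1,U_2\}=\{U,U_0\}$ and $\phi_t=U_1(t)\psi$. Suppose that $(1-f(H_S))\phi_t\to0$ for some $f\in C_c^\infty(-\infty,E-n)$ with $0\le f\le1$. Suppose also that $F(u')\phi_t\to0$ for every bounded continuous $F$ with $F(0)=0$. Then $U_2(t)^*U_1(t)\psi$ converges.*

*Proof.* We may assume $S\ne\emptyset$. Apply §5 to the ion $H_S$. Write $f=f(H_S)$, and take $f_1$ of the same type with $f_1f=f$. Put
$$B(t)=f_1\overline\Phi f_1,\qquad Q(t)=-t\,f(\mathbf DB)f+Ct^{-\kappa}.$$
The operators $B$, $t\mathbf DB$ and $Q$ are uniformly bounded. By Proposition 5.1 we can arrange that $\langle\xi,Q\xi\rangle\ge c\,\overline{\mathcal Q_t(f\xi)}\geq 0$.

**Step 1: an inequality between $B$ and $Q$.** Let $\chi(u')\in C_c^\infty(\mathbb B^S)$ be symmetric and equal to $1$ on $\operatorname{supp}I_1$. We claim that
$$f\chi\,(B+c|u'|^4)\,\chi f\preceq CQ.\tag{7.1}$$
On $\mathbb B$ we have $F_0\le\eta^2$, and
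$$\sigma^2u\cdot q-\ell=\zeta(\sqrt t\,u)^2\int_0^{|u|}r^{1+\epsilon}(1-r^2)^{-3/2}dr\ge\tfrac13\sigma^2|u|^2 .$$
So for regular $\phi$ and $\xi=\chi\phi$,
$$\langle\xi,\Phi\xi\rangle\preceq\sum_i\Big(\|\sigma_iu_i\xi\|_+\|\omega_i^{-1/2}\pi_i\sigma_i\xi\|-\tfrac13\|\sigma_iu_i\xi\|^2+C_1\|\eta_i\xi\|^2\Big).$$
By Lemma 2.1(b), the right side is $\preceq C\mathcal Q_t(\phi)-c\langle\xi,|u'|^4\xi\rangle$. Averaging and using Lemma 2.1(a) gives (7.1).

**Step 2: functions of $B$.** We claim that
$$[B,f]\approx0,\qquad[B,g(u)]\approx0,\qquad[B,Q]\approx0,\tag{7.2}$$
for every $g$ that is symmetric in $S$ and bounded with all derivatives. The first two relations follow from (2.2) and Lemma 2.1(a).

For the third, note that $B\approx f_1\Phi f_1$. Up to a scalar, $Q$ is an average of operators $f_s^*Xf_s$, with $f_s=e^{-isH_S}f$ and $X=-t\mathbf D\Phi$. We have
$$[f_1\Phi f_1,f_s^*Xf_s]=f_1[\Phi,f_s^*Xf_s]f_1 .$$
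By (2.2) it suffices to show $[\Phi,X]=O_+(t^{-\kappa})$.

The part $t\partial_t\Phi$ is a first-order operator with bounded $t^{-1/2}$-slow coefficients, so it satisfies this bound.

For the other part put $A=t\Phi$. Its one-particle coefficients vanish near the nuclei, and their derivatives of order $k$ are $O(\langle x\rangle^{1-k})$, uniformly in $t$. So commutation with $A$ preserves the symbol classes
$$|\partial_x^\alpha\partial_p^\beta m|\le C_{\alpha\beta}\langle x\rangle^{-|\alpha|}\omega^{s-|\beta|}.$$
Applying the vector field of $A$ once or twice to a Coulomb potential gives a function bounded by a multiple of that potential. By Kato's inequality, $[A,[A,H_S]]=O_+(1)$. Hence $[\Phi,t[H_S,\Phi]]=O_+(1/t)$, which proves (7.2).

Fix one exponent $\kappa$ valid so far, and put $\delta=\kappa/20$. Let $F_t$ be functions with $C^4$ norm $O(t^{5\delta})$ on a fixed neighbourhood of the spectra of the $B(t)$. Use Fourier inversion, (7.2), and
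$$\mathbf De^{isB}=i\int_0^se^{irB}(\mathbf DB)e^{i(s-r)B}dr .$$
It follows that $F_t(B)$ commutes with $f$, $g(u)$ and $Q$ up to $O(t^{5\delta-\kappa})$, and that
$$t\,f\,\mathbf D\big(F_t(B)\big)f\approx f\,(t\partial_tF_t)(B)\,f-F_t'(B)\,Q.\tag{7.3}$$
In particular, adding $t^{-1}I$ or $t^{-1}I_0$ to the generator does not change (7.3).

**Step 3: integral estimates.** Call a family $X(t)$ *square integrable* if
$$\int^\infty\|X(t)U_k(t)\xi\|^2\frac{dt}t\le C\|\xi\|^2\qquad(k=1,2).$$
Choose a smooth nondecreasing $\theta$ with $\theta=0$ on $(-\infty,-2]$, $\theta=1$ on $[-1,\infty)$, and $(\theta^2)'=\vartheta^2$ for a smooth $\vartheta$. Put $\Gamma(t)=f\,\theta^2(t^\delta B)f$. By (7.3),
$$-t\,\mathbf D\Gamma\approx R:=t^\delta\vartheta(t^\delta B)\,Q\,\vartheta(t^\delta B)+\delta f\,|t^\delta B|\,\vartheta^2(t^\delta B)f\ \ge0 .$$
Since $\Gamma$ is bounded, $R^{1/2}$ is square integrable.

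Next put $b_s=\theta(t^\delta B)(B+3t^{-\delta})^s$, and apply (7.3) to the uniformly bounded functions
$$F_t(z)=t^{-\delta/4}F(t^\delta z),\qquad F(z)=\int_{-2}^z\theta(r)^2(r+3)^{-3/4}dr .$$
Since $zF'-F/4$ is bounded, $t\partial_tF_t=O(t^{-\delta/4})$. Also $F_t'(B)=b_{-3/8}^2$. So $Q^{1/2}b_{-3/8}$ is square integrable.

Multiply (7.1) on both sides by $b_{-3/8}$. We have $Bb_{-3/8}^2=b_{1/8}^2+O(t^{-\delta/4})$ and $I_1^4\le C\chi^2|u'|^4$. It follows that
$$X_1=\chi b_{1/8}f\qquad\text{and}\qquad X_2=I_1^2b_{-3/8}f$$
are square integrable. So is $X_3=I_1b_{-1/8}f$, because $X_3^*X_3\approx X_1^*X_2$.

Finally $I_1\Gamma\approx X_1^*X_3$. Therefore
$$t\frac d{dt}\,U_2^*\Gamma U_1\approx U_2^*\big(-R\pm iX_1^*X_3\big)U_1 .$$
By Cauchy–Schwarz, $U_2^*\Gamma U_1$ converges strongly.

**Step 4: removing $\Gamma$.** The coefficients of $\Phi$ are $O(\min(|u'|,1))$. The hypotheses and Lemma 2.1(b) therefore give $B(s)\phi_s\to0$.

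Fix $t$, and for $s\ge t$ consider
$$\langle\phi_s,f\,\theta^2(t^\delta B(s))f\phi_s\rangle .$$
As $s\to\infty$ this tends to $\|\psi\|^2$, since $\theta(0)=1$. By (7.3) and $Q\ge0$, its derivative is at most $Cs^{-1-\kappa'}$ for some $\kappa'>0$, uniformly in $t\le s$. Hence
$$\langle\phi_t,\Gamma(t)\phi_t\rangle\ge\|\psi\|^2-Ct^{-\kappa'}.$$
As $0\le\Gamma\le1$, we get $(1-\Gamma(t))\phi_t\to0$. Step 3 completes the proof. ∎

## 8. States with zero velocity are bound

**Proposition 8.1.** (i) *Let $\psi\in\mathcal H_N\cap\operatorname{Ran}1(H\le E)$. If $\psi_t=e^{-itH}\psi$ concentrates on $\{0\}$, then $\psi\in\mathcal H_{\rm pp}(H_N)$.*

(ii) *Below $E$, the eigenvalues of $H_N$, counted with multiplicity, accumulate only at thresholds.*

*Proof.* (i) Bound states concentrate on $\{0\}$. So we may assume that $\psi$ is a unit vector in the continuous subspace, and derive a contradiction.

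For bounded functions of $t$, let $\mathbb M$ be the limit of $t_1^{-1}\int_0^{t_1}$ along a fixed ultrafilter as $t_1\to\infty$. It is linear, positive and translation invariant.

*Distant electrons are at rest on average.* By (4.3),
$$\lim_{R\to\infty}\mathbb M\|\rho_{ij}^{1/2}\zeta(x_i/R)\psi_t\|^2=0.\tag{8.1}$$
Apply Lemma 2.2, with $\lambda=1/R$, to
$$A=\operatorname{Re}\sum_i\zeta(x_i/R)^2\big(1-\zeta(x_i/\delta t_1)\big)\,x_i\cdot p_i .$$
Since $A=O_+(\delta t_1)$, the mean of $\langle\psi_t,i[H,A]\psi_t\rangle$ over $[0,t_1]$ is $O(\delta)$.

The terms supported in $|x_i|\ge\delta t_1$ tend to zero uniformly on $[0,t_1]$, by concentration and Lemma 2.1(b). The interaction terms are controlled by (8.1). The derivative of the field $\zeta(x/R)^2x$ is at least $\zeta(x/R)^2$ as a matrix. Letting $t_1\to\infty$, then $\delta\to0$, then $R\to\infty$, we obtain
$$\lim_{R\to\infty}\mathbb M\|\omega_i^{-1/2}p_i\,\zeta(x_i/R)\psi_t\|^2=0.\tag{8.2}$$

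For a set $S$ of $N-n$ electrons, put
$$Z_R=\prod_{i\in S}\big(1-\zeta(4x_i/R)\big)\prod_{j\notin S}\zeta(x_j/R).$$
Since $\omega-1\le p^2/\omega$, relations (8.1) and (8.2) show that the nonnegative operator $H^0_{S^c}-n$ has mean expectation tending to zero in $Z_R\psi_t$. With Lemma 2.1(c), this gives for every $F\in C_c^\infty(\mathbb R)$
$$\lim_{R\to\infty}\mathbb M\big\|\big(Z_RF(H)-F(H_S+n)Z_R\big)\psi_t\big\|^2=0.\tag{8.3}$$
The convergence is uniform for the family $e^{-isz}F(z)$ with $s$ bounded.

*No mass remains.* Let $\Pi_\varphi$ be the projection onto a unit vector $\varphi\in\mathcal H_{N-n}$, acting on the electrons of $S$. We claim that
$$\lim_{R\to\infty}\mathbb M\|\Pi_\varphi Z_R\psi_t\|^2=0.\tag{8.4}$$

Suppose first that $\varphi$ lies in the continuous subspace of $H_S$. By (8.3) and translation invariance of $\mathbb M$, the upper limit is at most $\|\overline{\Pi_\varphi}\|$, with the average taken under $H_S$. This tends to zero as $\tau\to\infty$, by RAGE.

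Suppose next that $H_S\varphi=\mu\varphi$. By (8.3), the upper limit is at most $\|F(H)\psi\|^2$ for every $F$ with $F(\mu+n)=1$. This can be made arbitrarily small, because the spectral measure of $\psi$ is continuous. Linearity and density give (8.4).

The operator $1(\max_{i\in S}|x_i|\le r)F(H_S+n)$ is compact on $\mathcal H_{N-n}$. So (8.3) and (8.4) imply, for every fixed $r$ and every $S$,
$$\lim_{R\to\infty}\mathbb M\big\|1(\max_{i\in S}|x_i|\le r)Z_R\psi_t\big\|^2=0 .$$
For $R\geq 4r$, each configuration either has an electron with $r<|x_i|<2R$, or lies where one of these cutoffs equals $1$. Put $m(r)=\mathbb M\|1(|x_1|\le r)\psi_t\|^2$. We conclude that
$$1\le N\big(\lim_{R\to\infty}m(R)-m(r)\big).$$
Since $m$ is bounded and increasing, this is false for large $r$.

(ii) Suppose that orthonormal eigenvectors $\psi_k$ have eigenvalues converging to a non-threshold $\mu_0<E$. Repeat the proof with $\mathbb M$ an ultrafilter limit in $k$.

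Relation (8.1) follows as before. Relation (8.2) follows from $\langle\psi_k,[H,A]\psi_k\rangle=0$, after removing the outer cutoff for each $k$. The continuous case of (8.4) is unchanged.

If $\varphi$ is an eigenvector and $n\ge1$, choose $F$ vanishing near $\mu_0$. If $n=0$, use $\psi_k\rightharpoonup0$. We reach the same contradiction. ∎

## 9. Proof of Theorem 2

Time reversal commutes with $H_N$, so it suffices to treat $t\to+\infty$. We keep the notation of §7, and put
$$\mathcal D(t)=\exp\big(-itH_a-i\log t\;I_0(v'')\big).$$
Note that $I_a(0,v'')=I_n^{\rm as}(v'')$.

**The escaping electrons.** Both $\mathcal D(t)^*U_0(t)$ and its adjoint converge strongly. To see this, let $\xi$ be a Schwartz function. Under either evolution, the Heisenberg derivative of $x''-tv''$ is $O(1/t)$. So $u''-v''$, applied to the evolved state, is $O(t^{-1}\log t)$. Fourier inversion and Duhamel's formula give
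$$\|(I_0(u'')-I_0(v''))\phi\|\le C\|(u''-v'')\phi\|+Ct^{-1}\|\phi\| .$$
The difference of the generators is therefore $O(t^{-2}\log t)$ on the evolved state, and Cook's method applies. The same estimates show that
$$\mathcal D(t)^*F(u'')\mathcal D(t)\to F(v'')\quad\text{strongly}\tag{9.1}$$
for bounded continuous $F$.

**Existence.** Consider $\xi=\varphi\otimes\xi''$, where $\varphi$ is an eigenvector of $H_{N-n}$. Assume that $\xi''$ has small compact momentum support, on which the velocities are distinct and nonzero and the total energy is below some $E<E_N+\Delta$. After antisymmetrization in the escaping electrons, such vectors span a dense subspace of $\operatorname{Ran}1(H_n^{\rm as}<E_N+\Delta)$.

Choose $\nu$ above the speeds that occur. Choose a product cutoff $J$ equal to $1$ on the compact set $K\subset Z_a$ of the corresponding points $(0,v'')$. Then $\mathcal D_n(t)\xi=\mathcal D(t)\xi$ concentrates on $K$.

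By the preceding paragraph and Proposition 7.1, $\mathcal D_n(t)\xi=U(t)\psi'+o(1)$ for some $\psi'$. This also equals $J(u)f(H_a)U(t)\psi'+o(1)$ for a suitable $f$. The second limit in Proposition 6.1 now shows that $\Omega_n^+$ exists.

**Isometry.** Families that concentrate on disjoint compact sets are asymptotically orthogonal. So different channels have orthogonal ranges. For the same reason, only the $n!\,(N-n)!$ permutations preserving $S$ contribute to the limit of $\|\mathcal A\mathcal D_n(t)\xi\|^2$. Hence $\Omega_n^+$ is isometric.

Since $\mathcal D_n(t)^*\mathcal D_n(t+s)\to e^{-isH_n^{\rm as}}$ strongly, $\Omega_n^+$ intertwines $H_n^{\rm as}$ and $H_N$.

**Completeness.** Let $\psi$, $a$, $J$, $K$ be as in Proposition 6.2, with the electrons of $S$ labelled first. By Lemma 2.1(c), $J\psi_t-f(H_a)J\psi_t\to0$. Also $H_S\le H_a-n$. So Propositions 6.1 and 7.1 and the first paragraph give
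$$J(u)\psi_t=\mathcal D(t)\xi+o(1).$$
Here $\xi$ is antisymmetric in $S$ and lies in $\operatorname{Ran}1(H_a<E)$.

Since $J\psi_t$ concentrates on $K$, relation (9.1) shows that $\xi$ is supported where $(0,v'')\in K$. Thus $\mathcal D(t)\xi=\mathcal D_n(t)\xi$.

Concentration also gives $F(u')e^{-itH_S}\xi\to0$ whenever $F$ is bounded and continuous with $F(0)=0$. Expand $\xi=\sum_k\varphi_k\otimes\xi_k''$ in an orthonormal basis $(\xi_k'')$ for the escaping electrons. Proposition 8.1(i), applied to the ion, shows that every $\varphi_k$ lies in $\mathcal H_{\rm pp}(H_{N-n})$.

By (6.1), $\psi_t-c\,\mathcal A\mathcal D_n(t)\xi\to0$. Antisymmetrizing $\xi$ in the escaping electrons does not change this. So $\psi\in\operatorname{Ran}\Omega_n^+$.

The range of $\bigoplus_n\Omega_n^+$ is closed, and $E<E_N+\Delta$ was arbitrary. This proves completeness below $E_N+\Delta$.

The operator $H_0^{\rm as}$ has pure point spectrum, and $H_n^{\rm as}$ is absolutely continuous for $n\ge1$. So $H_N$ has no singular continuous spectrum in this range. The statement on eigenvalues is Proposition 8.1(ii). This proves Theorem 2 and, with Theorem 3, Theorem 1. ∎

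## References

1. W. Amrein, A. Boutet de Monvel, V. Georgescu, *$C_0$-Groups, Commutator Methods and Spectral Theory of $N$-Body Hamiltonians*, Birkhäuser, 1996.
2. M. Breeling, A. Soffer, Three-body dispersive scattering, arXiv:1901.09438.
3. M. Damak, On the spectral theory of dispersive $N$-body Hamiltonians, J. Math. Phys. 40 (1999).
4. P. Deift, B. Simon, A time-dependent approach to the completeness of multiparticle quantum systems, Comm. Pure Appl. Math. 30 (1977).
5. J. Dereziński, The Mourre estimate for dispersive $N$-body Schrödinger operators, Trans. Amer. Math. Soc. 317 (1990).
6. J. Dereziński, Asymptotic completeness of long-range $N$-body quantum systems, Ann. of Math. 138 (1993).
7. J. Dereziński, C. Gérard, *Scattering Theory of Classical and Quantum $N$-Particle Systems*, Springer, 1997.
8. V. Enss, Asymptotic observables on scattering states, Comm. Math. Phys. 89 (1983).
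9. W. D. Evans, P. Perry, H. Siedentop, The spectrum of relativistic one-electron atoms according to Bethe and Salpeter, Comm. Math. Phys. 178 (1996).
10. C. Gérard, The Mourre estimate for regular dispersive systems, Ann. Inst. H. Poincaré Phys. Théor. 54 (1991).
11. G. M. Graf, Asymptotic completeness for $N$-body short-range quantum systems: a new proof, Comm. Math. Phys. 132 (1990).
12. L. Hörmander, *The Analysis of Linear Partial Differential Operators III*, Springer, 1985.
13. D. H. Jakubaßa-Amundsen, Localization of the essential spectrum for relativistic $N$-electron ions and atoms, Doc. Math. 10 (2005).
14. J. Lampart, M. Lewin, A many-body RAGE theorem, Comm. Math. Phys. 340 (2015).
15. R. T. Lewis, H. Siedentop, S. Vugalter, The essential spectrum of relativistic multi-particle operators, Ann. Inst. H. Poincaré Phys. Théor. 67 (1997).
16. O. Matte, E. Stockmeyer, Spectral theory of no-pair Hamiltonians, arXiv:0803.1652.
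17. S. Morozov, Essential spectrum of multiparticle Brown–Ravenhall operators in external field, arXiv:0802.0453.
18. S. Morozov, Exponential decay of eigenfunctions of Brown–Ravenhall operators, arXiv:0903.5276.
19. S. Morozov, S. Vugalter, Stability of atoms in the Brown–Ravenhall model, Ann. Henri Poincaré 7 (2006).
20. I. M. Sigal, A. Soffer, The $N$-particle scattering problem: asymptotic completeness for short-range systems, Ann. of Math. 126 (1987).
21. I. M. Sigal, A. Soffer, Asymptotic completeness of $N$-particle long-range scattering, J. Amer. Math. Soc. 7 (1994).
22. L. Zieliński, Scattering for a dispersive charge transfer model, Ann. Inst. H. Poincaré Phys. Théor. 67 (1997).
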